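# The Brunet–Derrida–Mueller–Munier correction for infinite-bin models, branching with selection, and the noisy FKPP equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brunet, Derrida, Mueller and Munier predicted in 2006 that the speed of a noisy pulled front with population size $N$ is given by the Brunet–Derrida formula with $\log N$ replaced by $\log N+3\log\log N$. We prove this, with error $O(\log^{-3}N)$, for a general class of branching systems with competition. The result covers the infinite-bin model, the $N$-branching random walk, the $N$-branching Brownian motion and the FKPP equation with Wright–Fisher noise. It also proves the expansion conjectured by Mallein and Ramassamy for the longest path in sparse Barak–Erdős graphs.

## 1. Introduction

In the infinite-bin model of Foss and Konstantopoulos [FK], balls sit in bins indexed by $\mathbb Z$. At each step a rank $k$ is drawn from a law $\mu$, and a ball is added one bin to the right of the $k$th rightmost ball. Mallein, Ramassamy and Singh [MRS] study the freezing of the bins behind the front, and describe the model as a branching process with rank-based selection.

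The central quantity of the model is the speed $v_\mu$ of its front. For finitely supported $\mu$, the average content of a frozen bin is $1/v_\mu$ [MR]. For $\mu$ geometric with parameter $p$, the speed is the linear growth rate $C_{\rm BE}(p)$ of the longest path in the Barak–Erdős graph, in which each edge $i\to j$ with $i<j$ is present independently with probability $p$. See [FK] and the survey [FKMR].

Brunet and Derrida [BD] predicted that selection with population size $N$ slows such a front by an explicit multiple of $\log^{-2}N$. Brunet, Derrida, Mueller and Munier [BDMM] then predicted that rare fluctuations produce a universal second correction. It amounts to replacing $\log N$ by
$$L_N=\log N+3\log\log N .$$

### Previous results

- Bérard and Gouéré [BG] proved the first correction for the $N$-branching random walk, with error $o(\log^{-2}N)$. See [Mal] for general reproduction laws and [Me] for the $N$-branching Brownian motion.
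- Mueller, Mytnik and Quastel [MMQ] proved it for the noisy FKPP equation, with error $O(\log\log N/\log^3N)$. The conjectured coefficient of that term is $6\pi^2$. Their upper bound has coefficient $8\pi^2$, and their lower bound has a negative coefficient.
- Berestycki, Berestycki and Schweinsberg [BBS] exhibited the scale $L_N$ for branching Brownian motion with absorption. Maillard [Mai] described the $N$-branching Brownian motion over times of order $\log^3N$, from a specially prepared initial state, with a centring given by $L_N$. As he points out, this does not determine the asymptotic speed.
- Mallein and Ramassamy [MR] proved $C_{\rm BE}(p)=ep-(\frac12\pi^2e+o(1))\,p/\log^2p$ as $p\to0$, and conjectured the next term.

To our knowledge, the second correction to the speed has not been established for any of these models.

### New results

A *configuration* is a finite nonempty multiset $\mathbf x\subset\mathbb R$, identified with its counting measure. Write $\langle\mathbf x,f\rangle=\sum_{x\in\mathbf x}f(x)$ and $e_\theta(x)=e^{\theta x}$.

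A *reproduction law* is a random configuration $\mathcal P$, giving the displacements of the children of a particle. Put $\Lambda(\theta)=\log\mathbf E\langle\mathcal P,e_\theta\rangle$. We assume that there are $0<\alpha<\theta_*<2\alpha$ with
$$\mathbf E\langle\mathcal P,e_\alpha\rangle^2<\infty,\qquad \theta_*\Lambda'(\theta_*)=\Lambda(\theta_*),\qquad \Lambda''(\theta_*)>0. \tag{R}$$
The first condition makes $\Lambda$ finite on $[\alpha,2\alpha]$.

**Theorem 1.** *The following hold as $N\to\infty$.*

**(a) Infinite-bin model.** *Fix $A\ge1$. Uniformly over laws $\mu$ satisfying $1-Ak/N\le N\mu(k)\le1$ for all $k\geq 1$,*
$$Nv_\mu=e-\frac{\pi^2e}{2L_N^2}+O(\log^{-3}N).$$
*This includes the uniform law on $\{1,\dots,N\}$ and the geometric law with $p=1/N$. In particular, as $p\to0$,*
$$C_{\rm BE}(p)=ep-\frac{\pi^2e\,p}{2\log^2(1/p)}+\frac{3\pi^2e\,p\log\log(1/p)}{\log^3(1/p)}+O\Big(\frac p{\log^3(1/p)}\Big).$$

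**(b) $N$-branching random walk.** *Assume (R) and $\mathbf E(\max\mathcal P)^2<\infty$. If the $N$ rightmost children are kept in each generation, the speed is*
$$\Lambda'(\theta_*)-\frac{\pi^2\theta_*\Lambda''(\theta_*)}{2L_N^2}+O(\log^{-3}N). \tag{1}$$

**(c) $N$-branching Brownian motion.** *With standard Brownian motion and binary branching at rate one, the speed is*
$$\sqrt2-\frac{\pi^2}{\sqrt2\,L_N^2}+O(\log^{-3}N).$$

**(d) Noisy FKPP equation.** *The front speed of $\partial_tu=\partial_x^2u+u(1-u)+\sqrt{u(1-u)/N}\,\dot W$ is*
$$2-\frac{\pi^2}{\log^2N}+\frac{6\pi^2\log\log N}{\log^3N}+O(\log^{-3}N).$$

Part (b) includes every law treated in [BG], lattice or not. All four parts follow from one general theorem.

## 2. The general theorem

Let $(X_n)$ be a translation-invariant Markov chain on configurations. Given $X_0=\mathbf x$, let $Y_1$ be the *free offspring* of $\mathbf x$: each $x\in\mathbf x$ is replaced by an independent copy of $x+\mathcal P$. For parameters $N,B\ge1$, consider the following conditions, each required for every $\mathbf x$.

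**(A1) Thinning.** $X_1$ and $Y_1$ are coupled so that $X_1\le Y_1$ as measures.

**(A2) Crowding causes losses.** For every $y\in\mathbb R$,
$$\mathbf E_{\mathbf x}(Y_1-X_1)([y-B,y+B])\ge B^{-1}\mathbf x([y,y+1])-N.$$

**(A3) Losses are at most quadratic.**
$$\mathbf E_{\mathbf x}\langle Y_1-X_1,e_{2\alpha}\rangle\le\frac BN\langle\mathbf x,e_\alpha\rangle^2.$$

**(A4) Attractiveness.** For every $n$, adding particles to $\mathbf x$ stochastically increases $\max X_n$. Moreover $\mathbf E_{\delta_0}(\max X_1)^2\le B$.

Write $m_n(\mathbf x)=\mathbf E_{\mathbf x}\max X_n$.

**Theorem 2.** *Assume (R) and (A1)–(A4). Then $\lim_n m_n(\delta_0)/n$ exists. For large $N$ and every $\mathbf x$, both $\liminf_n m_n(\mathbf x)/n$ and $\limsup_n m_n(\mathbf x)/n$ have the form (1). The implied constant and the threshold for $N$ depend only on $\mathcal P,\alpha,B$.*

The error term is optimal in this generality. Indeed, the hypotheses persist when $(N,B)$ is replaced by $(2N,2B)$, which changes the main term of (1) by order $\log^{-3}N$.

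**Method.** The strip of width $L_N$ and the weight $e^x\sin(\pi x/L_N)$ come from [BDMM], [BBS] and [Mai]. Restarting arguments for speeds appear in [BG] and [MMQ].

Our upper bound comes from a Lyapunov function anchored at the running maximum. For the lower bound, we do not try to keep a comparison population below $N$ at all times. Instead, we estimate the weight that competition removes. By (A3) this takes only a second moment at a single time, and the expected loss is $O(L_N^{-3})$ per step.

### Normalisation

Constants $c,C>0$ depend only on $\mathcal P,\alpha,B$ and may change from line to line. We always take $N$ large.

Apply the map $x\mapsto\theta_*(x-n\Lambda'(\theta_*))$ at time $n$. After changing $B$, we may assume
$$\theta_*=1,\qquad\Lambda(1)=\Lambda'(1)=0,\qquad \tfrac12<\alpha<1.$$
To see that (A2) is preserved, cover an interval of length $1/\theta_*$ by unit intervals and use the most populated one. Set
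$$\sigma^2=\Lambda''(1),\qquad\delta=\min(1-\alpha,2\alpha-1),\qquad L=\lfloor L_N\rfloor,\qquad\varepsilon_L=\frac{\pi^2\sigma^2}{2L^2}.$$
We must show that the speed is $-\varepsilon_L+O(L^{-3})$. The choice of $L$ enters through
$$cN\le e^L/L^3\le CN. \tag{2}$$

For some $\varepsilon\in[0,\varepsilon_L]$, to be chosen separately for each bound, we add $\varepsilon n$ to all positions at time $n$. **We use this moving frame until the end of Section 5.** Conditions (A1)–(A4) persist with a larger $B$ that does not depend on $\varepsilon$.

Define a random variable $\xi$ by $\mathbf Ef(\xi)=\mathbf E\langle\mathcal P,e_1f\rangle$. It has mean zero and variance $\sigma^2$, and $\mathbf Ee^{\delta|\xi|}<\infty$. With $\zeta=\xi+\varepsilon$,
$$\mathbf E_{\mathbf x}\langle Y_1,e_1f\rangle=\langle\mathbf x,e_1Pf\rangle,\qquad\text{where } Pf(x)=e^\varepsilon\,\mathbf Ef(x+\zeta). \tag{3}$$
Minkowski's inequality and independence of the families give, respectively,
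$$\mathbf E_{\mathbf x}\langle Y_1,e_\alpha\rangle^2\le C\langle\mathbf x,e_\alpha\rangle^2,\qquad \operatorname{Var}_{\mathbf x}\langle Y_1,F\rangle\le C\langle\mathbf x,e_{2\alpha}\rangle\ \text{ if }|F|\le e_\alpha. \tag{4}$$

By (A4), (A1), (3) and Jensen's inequality,
$$\max\mathbf x+m_n(\delta_0)\le m_n(\mathbf x)\le\log\langle\mathbf x,e_1\rangle+\varepsilon n. \tag{5}$$
Hence $m_n(\delta_0)$ is superadditive and at least $-Cn$, and $m_n(\delta_0)/n$ has a finite limit.

## 3. Random walk in a strip

Put
$$I=[0,L],\qquad d(x)=1+\min(x,L-x),\qquad Qf=\mathbf 1_I\,P(f\mathbf 1_I).$$

**Lemma 3.** *There is an integer $J\geq1$ such that the following holds for every sufficiently large $K$, once $L$ is large in terms of $K$. For every $\varepsilon\in[0,\varepsilon_L]$ there are a number $\rho>0$ and a smooth function $h$ on $I$ with*
$$|\log\rho-\varepsilon+\varepsilon_L|\le C_KL^{-3},$$
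$$|h'|\le3,\qquad h\ge K/4,\qquad d/2\le h\le2Kd,\qquad Qh\le\rho h\quad\text{on }I.$$
*Moreover, $PH\le\rho H$ on $[J,L]$, where*
$$H(y)=\begin{cases}h(0),&y<0,\\ h(y),&y\in I,\\ (h(L)+y-L)\,e^{L-y},&y>L.\end{cases}$$

*Proof.* Let $\omega=\pi/(L+2K)$ and $z=\beta+i\omega$ with $|\beta|\le\omega$. Then
$$\log\big(e^\varepsilon\mathbf Ee^{z\zeta}\big)=\varepsilon+\varepsilon z+\sigma^2z^2/2+O(\omega^3).$$
The imaginary part is $\omega(\varepsilon+\sigma^2\beta)+O(\omega^3)$. By the intermediate value theorem it vanishes for some $\beta=O(L^{-2})$. For this $\beta$, the number $\rho=e^\varepsilon\mathbf Ee^{z\zeta}$ is positive and satisfies the stated estimate.

Define, on all of $\mathbb R$,
$$g(y)=\omega^{-1}e^{\beta y}\sin(\omega(y+K)),\qquad b(y)=e^{-\delta y}+e^{\delta(y-L)},\qquad h=g-b.$$
Then $Pg=\rho g$. Since $\mathbf Ee^{\pm\delta\xi}>1$, there is $c_0>0$, independent of $K$, such that $Pb\ge(\rho+c_0)b$ for large $L$. Thus
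$$Ph\le\rho h-c_0b. \tag{6}$$
Choose $J$ so that, for all $\varepsilon\in[0,1]$,
$$(3/\delta)\,e^\varepsilon\,\mathbf E\big[e^{\delta|\zeta|};|\zeta|>J\big]\le c_0. \tag{7}$$

For large $L$, at distance $t\ge0$ from $I$ we have $|h'|\le3e^{\delta t}$. On $[-K,L+K]$, the ratio of $g(y)$ to $K+\min(y,L-y)$ lies in $[\frac12,2]$. For large $K$ this gives the stated bounds on $h$, and also
$$h\ge K/4\quad\text{and}\quad h+h'\ge1\qquad\text{on }[-J,L+J].$$
In particular $e^th(L+t)\ge h(L)+t$ for $0\le t\le J$. So $H\le h$ on $[0,L+J]$.

Now take either $f=h\mathbf 1_I$ and $x\in I$, or $f=H$ and $x\in[J,L]$. In both cases $f\le h$ on $[x-J,x+J]$. Outside $I$, the function $f$ is at most the value of $h$ at the nearer endpoint of $I$. The bound on $h'$ therefore gives $f\le h+(3/\delta)b$ everywhere. Since $b(x+\zeta)\le e^{\delta|\zeta|}b(x)$, (7) and (6) yield
$$Pf(x)\le Ph(x)+c_0b(x)\le\rho h(x).\qquad\square$$

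**Lemma 4.** *Let $\varepsilon=\varepsilon_L$ and fix $\lambda\in(0,1)$. For $n\le L^3$ and $x,y\in I$,*
$$Q^nd(x)\le Cd(x). \tag{8}$$
*If in addition $n\ge L^2$ or $|x-y|\ge\lambda L/2$, then*
$$Q^n\mathbf 1_{[y,y+1]}(x)\le C_\lambda\,d(x)d(y)L^{-3}. \tag{9}$$

*Proof.* Lemma 3 with a fixed $K$ gives (8), because $\rho^n\le C$. By (8), the case $n>L^2$ of (9) follows from the case $n=L^2$. So let $n\le L^2$.

Let $S$ be the random walk with steps distributed as $\xi$. We use three classical bounds for centred walks of finite positive variance ([P, Ch. III] and [LL, Theorem 5.1.7]). For $z\in\mathbb R$, $a\ge0$ and $k,r\ge1$,
$$\mathbf P(S_k\in[z,z+1])\le\frac C{\sqrt k},\qquad\mathbf P\big(\min_{j\le k}S_j\ge-a\big)\le\frac{C(1+a)}{\sqrt k}, \tag{10}$$
$$\mathbf P\big(S\text{ enters }[r,\infty)\text{ before }(-\infty,-a)\big)\le\frac{C(1+a)}r. \tag{11}$$
They also hold for $-S$. Moreover, uniformly in $k\ge1$,
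$$\mathbf P(S_k\in[z,z+1])\le C/|z|\qquad(|z|\ge2). \tag{12}$$
For $k=1$ this is Markov's inequality. For $k\ge2$, split the sum into two halves. One half must have modulus at least $|z|/4$, which has probability at most $C\sqrt k/|z|$. Then apply (10) to the other half.

Let $\hat S_j=S_{n-j}-S_n$ be the reversed walk. Since $\varepsilon n\le C$, the left side of (9) is at most $C$ times the probability that
$$x+S_j\in[-C,L+C]\ \text{ and }\ y+\hat S_j\in[-C,L+C]\ \text{ for all }j\le n,\qquad|x+S_n-y|\le C. \tag{13}$$

Suppose $n=L^2$, and split the increments into thirds. By (10), the constraints on the first and last thirds have probabilities at most $Cd(x)/L$ and $Cd(y)/L$. Given these thirds, the sum of the middle third must lie in an interval of bounded length, which has probability at most $C/L$. This proves (9).

Suppose instead that $|x-y|\ge\ell:=\lambda L/2$. The probability that some step exceeds $\ell/10$ in modulus is at most $CL^2e^{-\delta\ell/10}$, so we may discard that event. Let $i$ and $j$ be the first times at which $|S|$ and $|\hat S|$, respectively, are at least $\ell/10$. Up to these times the two moduli are at most $\ell/5$.

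On (13) we therefore have $i<n-j$, and $S_{n-j}-S_i$ must lie in an interval of bounded length at distance at least $\ell/2$ from zero. For fixed values of $i$ and $j$, the three blocks of increments are independent. By (12), the middle block contributes at most $C/\ell$. By (11), the first block contributes at most $Cd(x)/\ell$ after summing over $i$. Likewise the last block contributes at most $Cd(y)/\ell$ after summing over $j$. $\square$

## 4. The upper bound

This section uses only (A1) and (A2). Apply Lemma 3 with a large constant $K$, fixed below, and with $\varepsilon=\varepsilon_L-C_KL^{-3}$. Then $\rho\le1$. Define
$$\psi(y)=e^{y-L}H(y).$$
This function is positive and nondecreasing on $\mathbb R$, and
$$\psi(L+t)=\psi(L)+t\qquad(t\ge0). \tag{14}$$

**One step.** We claim that
$$\mathbf E_{\mathbf x}\langle X_1,\psi\rangle\le\langle\mathbf x,\psi\rangle+CNe^{-L}\qquad\text{whenever }\max\mathbf x\le L. \tag{15}$$

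We have $H(y)\le h(0)+3y^+$ everywhere, and $H\ge h(0)-3J$ on $(-\infty,J)$. On that half-line, for large $L$,
$$PH-H\le(e^\varepsilon-1)h(0)+3e^\varepsilon(J+\mathbf E|\zeta|)+3J\le C_1,$$
where $C_1$ does not depend on $K$. On $[J,L]$ we have $PH\le H$. Put $q_k=C_1e^{k+1-L}$ for integers $k<J$. By (3) and then (A2),
$$\begin{aligned}\mathbf E_{\mathbf x}\langle Y_1,\psi\rangle-\langle\mathbf x,\psi\rangle&\le\sum_{k<J}q_k\,\mathbf x([k,k+1])\\&\le BN\sum_{k<J}q_k+\mathbf E_{\mathbf x}\Big\langle Y_1-X_1,\ B\sum_{k<J}q_k\mathbf 1_{[k-B,k+B]}\Big\rangle.\end{aligned}$$
The first term is at most $CNe^{-L}$. The function in the second term is at most $C_2e^{y-L}\mathbf 1_{\{y\le J+B\}}$, with $C_2$ independent of $K$. Fix $K\ge4C_2$. This function is then at most $\psi$, and (15) follows.

**The Lyapunov function.** Set
$$a_n=\max_{k\le n}(\max X_k)-L,\qquad V_n=a_n+\langle X_n,\psi(\cdot-a_n)\rangle.$$
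Then, pathwise,
$$V_{n+1}\le a_n+\langle X_{n+1},\psi(\cdot-a_n)\rangle. \tag{16}$$
Indeed, suppose $a_{n+1}=a_n+t$ with $t>0$. A particle of $X_{n+1}$ then sits at $a_n+L+t$. By (14), replacing $a_n$ by $a_{n+1}$ lowers its contribution by exactly $t$. The other contributions do not increase.

Apply (15) to the translate $X_n-a_n$. With (16), this gives $\mathbf EV_{n+1}\le\mathbf EV_n+CNe^{-L}$. Since $\max X_n\le V_n+L$, we conclude from (2) that
$$\limsup_n\frac{m_n(\mathbf x)}n\le CNe^{-L}\le CL^{-3}.$$
Undoing the moving frame gives the upper bound $-\varepsilon_L+CL^{-3}$.

## 5. The lower bound

This section uses (A1), (A3) and (A4), with $\varepsilon=\varepsilon_L$. By (5) it suffices to prove
$$v':=\lim_n m_n(\delta_0)/n\ge-CL^{-3}. \tag{17}$$

### 5.1. Growth from one particle

**Lemma 5.** *There are a constant $\lambda\in(0,\frac14]$ and an integer $n_0\in[1,L]$ with the following property. Starting from $\delta_0$, with probability at least $c$, the configuration $X_{n_0}$ has at least $e^{2\lambda L}$ particles in some unit interval contained in $[-CL,CL]$.*

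*Proof.* By (A1), we can realise $X_n$ inside a free branching random walk $Z_n$, giving the particles of $Z_n-X_n$ independent offspring. By (4), $\mathbf E\langle Z_n,e_\alpha\rangle^2\le C^n$. By (A3),
$$\mathbf E\langle Z_{n+1}-X_{n+1},e_{2\alpha}\rangle\le C\,\mathbf E\langle Z_n-X_n,e_{2\alpha}\rangle+C^{n+1}/N.$$
Hence $\mathbf E\langle Z_n-X_n,e_{2\alpha}\rangle\le C^n/N$, with a larger $C$.

Since $\mathbf E\mathcal P(\mathbb R)=\mathbf Ee^{-\xi}>1$, there is $r$ with $m:=\mathbf E\mathcal P([-r,r])>1$. Keeping only children with displacement in $[-r,r]$ gives a supercritical Galton–Watson process of finite variance. By the Paley–Zygmund inequality, for $n\le L$,
$$\mathbf P\big(Z_n([-rn,rn+1])\ge m^n/2\big)\ge c.$$
The probability that $X_n$ and $Z_n$ differ on $[-rn,\infty)$ is at most $e^{2\alpha rn}C^n/N$. This tends to zero for $n=n_0=\lfloor c'L\rfloor$ if $c'$ is small. The pigeonhole principle finishes the proof. $\square$

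### 5.2. The process in the strip

Fix $\lambda$ from Lemma 5. Give a particle at $x$ the *weight* $Le^{x-L}$. Call a configuration *standard* if it lies in $[\lambda L,(1-\lambda)L]$ and its total weight lies in $[1,2]$. Each particle in this window has weight less than one. So every configuration in the window with total weight at least one contains a standard configuration.

In this subsection the chain starts from a standard configuration, and after every step we delete the particles outside $I$. We write:

- $Y_{n+1}$ for the free offspring of $X_n$;
- $X'_{n+1}\le Y_{n+1}$ for the result of one step of the chain from $X_n$;
- $X_{n+1}$ for the restriction of $X'_{n+1}$ to $I$.

If this process becomes empty, it stays empty. Let $\nu_n$ be the weighted measure
$$\nu_n(f)=Le^{-L}\langle X_n,e_1f\rangle.$$

**Lemma 6.** *For $n\le L^3$,*
$$\mathbf E\nu_n(1)\le C,\qquad\mathbf E\nu_n([y,y+1])\le Cd(y)L^{-2}\ \text{ if }y\in I,\ \min(y,L-y)\le\lambda L/2, \tag{18}$$
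$$e^{-2\alpha L}\,\mathbf E\langle X_n,e_{2\alpha}\rangle\le CL^{-3}, \tag{19}$$
$$\mathbf E\langle X_n,e_\alpha\rangle^2\le CN^2. \tag{20}$$

*Proof.* By (A1), it suffices to prove these bounds for the free branching random walk $Z_n$ killed outside $I$. For that process, $\mathbf E\nu_n(f)=\nu_0(Q^nf)$.

The second bound in (18) follows from (9). If $n\ge L^2$, it holds for all $y\in I$, and summing gives the first bound. If $n<L^2$, use $Q^n1\le e^{\varepsilon n}\le C$.

By (18), the left side of (19) is
$$L^{-1}\,\mathbf E\nu_n\big(e^{(2\alpha-1)(\cdot-L)}\big)\le CL^{-1}\Big(L^{-2}\sum_{j\ge0}(1+j)e^{-\delta j}+e^{-\delta\lambda L/2}\Big)\le CL^{-3}.$$

For (20), let $f(y)=e^{-(1-\alpha)y}\mathbf 1_I(y)$ and $k\le L^3$. Split $f$ at $\lambda L/2$. Apply (9) to the lower part and (8) to the upper part. This gives
$$Q^kf(x)\le Cd(x)L^{-3}\qquad(\lambda L\le x\le L).$$
In particular, $\mathbf E\langle Z_n,e_\alpha\rangle\le Ce^LL^{-3}\le CN$. For $x<\lambda L$, (8) gives $Q^kf(x)\le CL$. Combining the two ranges and using (2),
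$$e^xQ^kf(x)\le CNe^{\alpha(x-L)}\qquad(x\in I).$$
The process $\langle Z_k,e_1Q^{n-k}f\rangle$, $0\le k\le n$, is a martingale ending at $\langle Z_n,e_\alpha\rangle$. By (4) and (19),
$$\operatorname{Var}\langle Z_n,e_\alpha\rangle\le CN^2\sum_{k<n}e^{-2\alpha L}\,\mathbf E\langle Z_k,e_{2\alpha}\rangle\le CN^2.\qquad\square$$

The next lemma shows that branching noise and competition both act at rate at most $CL^{-3}$.

**Lemma 7.** *Let $f\ge0$ vanish outside $I$, and suppose that*
$$F(y):=Le^{y-L}f(y)\le\eta\min\big(e^{\alpha(y-L)},\,e^{2\alpha y-L}\big).$$
*Then for $n<L^3$,*
$$\nu_{n+1}(f)=\nu_n(Qf)+\Delta_n-D_n,$$
*where $\Delta_n$ has mean zero given the history up to time $n$, $D_n\ge0$, and*
$$\mathbf E\Delta_n^2\le C\eta^2L^{-3},\qquad\mathbf ED_n\le C\eta L^{-3}.$$

*Proof.* Take $\Delta_n=\langle Y_{n+1},F\rangle-\nu_n(Qf)$ and $D_n=\langle Y_{n+1}-X'_{n+1},F\rangle$. The claims about $\Delta_n$ follow from (3), (4) and (19). By (A3), (20) and (2),
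$$\mathbf ED_n\le\eta e^{-L}\frac BN\,\mathbf E\langle X_n,e_\alpha\rangle^2\le C\eta Ne^{-L}\le C\eta L^{-3}.\qquad\square$$

Let $I_{\rm mid}=[L/3,2L/3]$.

**Proposition 8.** *There are a constant $c_1\in(0,1)$ and a stopping time $\tau_0\in[1,L^3]$ such that, from every standard configuration,*
$$\mathbf P(\tau_0\ge cL^3)\ge\tfrac12,\qquad\mathbf P\big(\nu_{\tau_0}(I_{\rm mid})<c_1\big)\le e^{-c\sqrt L}.$$

*Proof.* Let $s(y)=\sin(\pi y/L)\mathbf 1_I(y)$ and $w=\sin(\pi\lambda)$. Define
$$W_n=\nu_n(s),\qquad G_n=\nu_n\big(s\mathbf 1_{[\sqrt L,\,L-\sqrt L]}\big).$$
Then $W_0=G_0\ge w$. For a small constant $\kappa$, put $T=\lfloor\kappa L\rfloor L^2$. Call the multiples of $L^2$ in $[0,T]$ *checkpoints*. Let $\tau_0$ be the first checkpoint with $G_n<w/2$, or $T$ if there is none.

*Step 1: $\tau_0=T$ with probability at least $1/2$.* We have $s(y)\ge\sin(\pi y/L)$ on $[-L,2L]$. Taylor expansion and the choice $\varepsilon=\varepsilon_L$ give, for $x\in I$,
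$$Qs(x)\ge e^\varepsilon\,\mathbf E\sin\frac{\pi(x+\zeta)}L-Ce^{-\delta L}\ge s(x)-CL^{-3}.$$
Since $Ls(y)\le\pi\min(y,L-y)$ on $I$, Lemma 7 applies to $s$ with $\eta=C$. Hence
$$W_{n+1}\ge W_n+\Delta_n-D_n-CL^{-3}\nu_n(1).$$
Doob's inequality and (18) give
$$\mathbf E\max_{n\le T}(W_0-W_n)\le C(\sqrt\kappa+\kappa).$$
Fix $\kappa$ so small that, with probability at least $3/4$, we have $W_n\ge3w/4$ for all $n\le T$.

By (18),
$$\mathbf E(W_n-G_n)\le C\sum_{1\le j\le\sqrt L+1}\frac jL\cdot\frac j{L^2}\le CL^{-3/2}.$$
There are at most $L$ checkpoints. So the probability that $W_n-G_n>w/4$ at one of them is $O(L^{-1/2})$. This proves Step 1.

*Step 2: weight returns to the middle.* Let $\tilde Q$ be defined like $Q$, with $I$ replaced by $\tilde I=[\frac12\sqrt L,\,L-\frac12\sqrt L]$. For $0\le j\le L^2$, put $f_j=\tilde Q^j\mathbf 1_{I_{\rm mid}}$. Then $0\le f_j\le C\mathbf 1_{\tilde I}$, so Lemma 7 applies to $f_j$ with $\eta=CLe^{-\delta\sqrt L/2}$. Since $Qf_j\ge f_{j+1}$, telescoping gives, for $n\le T-L^2$,
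$$\nu_{n+L^2}(I_{\rm mid})\ge\nu_n(f_{L^2})-\mathcal E_n,\qquad\mathbf E|\mathcal E_n|\le e^{-c\sqrt L}. \tag{21}$$

We claim that $f_{L^2}\ge c_2s$ on $[\sqrt L,L-\sqrt L]$, for a constant $c_2\in(0,1)$. The variable $\xi$ has an exponential moment. So the Komlós–Major–Tusnády theorem [KMT] couples $S$ with a Brownian motion $\mathcal B$ of variance $\sigma^2$ in such a way that
$$\mathbf P\Big(\max_{j\le L^2}|S_j+\varepsilon j-\mathcal B_j|>\tfrac14\sqrt L\Big)\le e^{-c\sqrt L}.$$
Let $x\in[\sqrt L,L-\sqrt L]$. With probability at least $c\,s(x)$, the path $x+\mathcal B$ stays in $[\frac34\sqrt L,L-\frac34\sqrt L]$ until time $L^2$ and ends in $[0.4L,0.6L]$. This follows by scaling, because the Dirichlet heat kernel of $[0,1]$ at times of order one is comparable to $\sin(\pi x)\sin(\pi y)$. Since $s(x)\ge L^{-1/2}$, the coupling error is negligible, and the claim follows.

By (21) and a union bound, outside an event of probability $e^{-c\sqrt L}$,
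$$\nu_{n+L^2}(I_{\rm mid})\ge c_2G_n-c_2w/4\qquad\text{at every checkpoint }n<T.$$
Apply this at $n=\tau_0-L^2$, where $G_n\ge w/2$. This proves the proposition with $c_1=c_2w/4$. $\square$

### 5.3. Concatenation

We construct a process $\tilde X$ by running the chain from $\delta_0$ and deleting particles in an adapted way, always keeping at least one. It runs in stages of two types. Each stage has a *reference point* $R$, which is at most the position of the rightmost particle at the start of the stage. We write $R'$ for the reference point of the next stage.

**Seed stage.** This starts from a single particle at $z$, with $R=z-L^2$, and lasts $n_0$ steps. Translate so that $z=0$.

Suppose the event of Lemma 5 occurs. If the unit interval in that lemma is translated to $[(1-\lambda)L-1,(1-\lambda)L]$, its particles have total weight at least one. We can therefore keep a set of the form $R'+\mathbf x$, with $\mathbf x$ standard and $R'\ge-CL$. We then begin a strip stage.

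Otherwise, keep only the rightmost particle and begin another seed stage.

Since $\mathbf Ee^{\max X_{n_0}}\le e^{\varepsilon n_0}$ and $m_{n_0}(\delta_0)\ge-CL$, we have $\mathbf E(\max X_{n_0})^-\le CL$. Therefore
$$\mathbf E(R'-R)\ge c(L^2-CL)-CL\ge0. \tag{22}$$

**Strip stage.** This starts from $R+\mathbf x$, with $\mathbf x$ standard. Translate so that $R=0$. Run the process of Section 5.2 until $\tau$, the minimum of $\tau_0$ and the extinction time. Call the stage *successful* if $\nu_\tau(I_{\rm mid})\ge c_1$. By Proposition 8, it fails with probability at most $e^{-c\sqrt L}$, and $\mathbf E\tau\ge cL^3$.

On success, shifting the particles of $I_{\rm mid}$ to the right by $\log(1/c_1)$ leaves them in $[\lambda L,(1-\lambda)L]$ and gives them total weight at least one. So we can keep a set $R'+\mathbf x'$, with $\mathbf x'$ standard and $R'=\log c_1$. We then begin another strip stage.

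On failure, replace the last deletion by keeping only the rightmost particle of $X'_\tau$, and begin a seed stage. Since $X_{\tau-1}$ is nonempty and lies in $I$, (A4) gives
$$\mathbf E\big[((\max X'_\tau)^-)^2\big]\le\sum_{n<L^3}\mathbf E\big[((\max X'_{n+1})^-)^2;\,X_n\ne0\big]\le CL^3.$$
By Cauchy–Schwarz, the expected loss of reference point due to failure is at most $C(L^2+L^{3/2})e^{-c\sqrt L}\le1$. Hence
$$\mathbf E(R'-R)\ge\log c_1-1\ge-CL^{-3}\,\mathbf E\tau. \tag{23}$$

**Conclusion.** Let $t_k\in[k,kL^3]$ be the time at which the $k$th stage ends. Summing (22) and (23),
$$\mathbf E\max\tilde X_{t_k}\ge-L^2-CL^{-3}\,\mathbf Et_k. \tag{24}$$

By (A4), deleting particles cannot increase $m_j(\cdot)$. So $(m_{n-j}(\tilde X_j))_{j\le n}$ is a supermartingale. For $n\ge kL^3$, optional stopping and (5) give
$$\mathbf E\max\tilde X_{t_k}\le\mathbf E\big[m_n(\delta_0)-m_{n-t_k}(\delta_0)\big].$$
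For each fixed $j$, the Cesàro means in $n$ of $m_n(\delta_0)-m_{n-j}(\delta_0)$ converge to $jv'$. Averaging over $n$ therefore yields $\mathbf E\max\tilde X_{t_k}\le v'\,\mathbf Et_k$.

Combine this with (24), divide by $\mathbf Et_k$, and let $k\to\infty$. This proves (17) and completes the proof of Theorem 2. $\square$

## 6. Proof of Theorem 1

We return to the original coordinates and check (A1)–(A4) for each model.

The continuous-time models are observed at integer times. We realise each inside its free branching process $(Y_t)$ by letting removed particles continue to move and reproduce as ghosts. This gives (A1). In each case (R) holds with $\alpha=3\theta_*/4$, and
$$\sup_{t\le1}\mathbf E\langle Y_t,e_\alpha\rangle^2\le C\langle\mathbf x,e_\alpha\rangle^2,\qquad \mathbf E\langle Y_1-X_1,e_{2\alpha}\rangle\le C\,\mathbf E\sum_{\rm removals}e^{2\alpha y}. \tag{25}$$
The last sum runs over the positions $y$ of the removals during $[0,1]$. The first bound is Minkowski's inequality, and the second is the branching property.

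### The $N$-branching random walk

Here $X_1$ consists of the $N$ rightmost particles of $Y_1$, or all of them if there are fewer. So (A1) holds.

For large $B$, we have $\mathbf EY_1([y-B,y+B])\ge\frac12\mathbf x([y,y+1])$. Since $X_1(\mathbb R)\le N$, this gives (A2).

A particle removed at $y$ has $N$ particles weakly to its right, so $Ne^{\alpha y}\le\langle Y_1,e_\alpha\rangle$. Thus
$$\langle Y_1-X_1,e_{2\alpha}\rangle\le N^{-1}\langle Y_1,e_\alpha\rangle^2, \tag{26}$$
and (4) gives (A3).

Write $\mathbf x\preceq\mathbf x'$ if $\mathbf x([y,\infty))\le\mathbf x'([y,\infty))$ for all $y$. As in [BG], this order is preserved if particles of equal rank receive the same offspring displacements. Together with $\mathbf E(\max\mathcal P)^2<\infty$, this gives (A4).

Starting from $N\delta_0$, the ratio $\max X_n/n$ converges almost surely and in $L^1$ by the subadditive ergodic theorem, as in [BG, Proposition 2]. Theorem 2 now proves (b).

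### The $N$-branching Brownian motion

Whenever there are more than $N$ particles, including at time zero, only the $N$ rightmost are kept. Here $\Lambda(\theta)=1+\theta^2/2$ and $\theta_*=\sqrt2$. Condition (A2) holds as above.

Removals at time zero are bounded as in (26). Later removals occur at rate $N$ when $N$ particles are present. They occur at the leftmost position $y$, for which
$$Ne^{2\alpha y}\le N^{-1}\langle Y_t,e_\alpha\rangle^2.$$
So (25) gives (A3).

For (A4), match particles by rank. Give matched particles the same Brownian increments and branching clocks, and rematch after each branching. This preserves $\preceq$. Comparison with the case $N=1$ shows that, from $\delta_0$, the variable $\max X_1$ lies between a Gaussian variable and $\max Y_1$. The speed exists by subadditivity as before, and (c) follows.

### The infinite-bin model

Perform the steps at rate $N$. Do nothing if the chosen rank exceeds the number of balls. The dynamics also makes sense for real positions.

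In the free process, every ball produces a child one unit to its right at rate one. Thus $\Lambda(\theta)=e^\theta$ and $\theta_*=1$. The second moment in (R) is finite, because
$$\tfrac{d}{dt}\mathbf E\langle Y_t,e_\alpha\rangle^2=2e^\alpha\,\mathbf E\langle Y_t,e_\alpha\rangle^2+e^{2\alpha}\,\mathbf E\langle Y_t,e_{2\alpha}\rangle.$$
The infinite-bin model is obtained by keeping a child of the ball of rank $k$ with probability $N\mu(k)$.

By time one, the initial balls in $[y,y+1]$ have on average $\mathbf x([y,y+1])$ free children, all in $[y+1,y+2]$. On average at most $N$ children are kept in total. This gives (A2).

Let $x_k$ be the position of the ball of rank $k$. Its children are removed at rate at most $Ak/N$, and $ke^{\alpha x_k}\le\langle Y_t,e_\alpha\rangle$. Hence
$$\sum_k(1-N\mu(k))\,e^{2\alpha(x_k+1)}\le\frac{Ae^{2\alpha}}N\langle Y_t,e_\alpha\rangle^2,$$
and (25) gives (A3).

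A step of rank $k$ increases $X([y,\infty))$ by one exactly when $k\le X([y-1,\infty))$. So using the same ranks preserves $\preceq$. From $\delta_0$ we also have $0\le\max X_1\le\max Y_1$. This gives (A4).

It remains to relate this process to $v_\mu$. By [MR], $v_\mu$ is the almost sure speed per step when the model starts with one ball in each bin $j\le0$. The front moves at most one bin per step, so it is also the speed in mean. This configuration dominates $\delta_0$, so Theorem 2 gives the lower bound in (a).

For the upper bound, let $\mu'$ be uniform on $\{1,\dots,N'\}$, where $N'=\lfloor N\rfloor$. Then $\mu([1,k])\le\mu'([1,k])$ for all $k$, so $v_\mu\le v_{\mu'}$ by the same monotonicity. Under $\mu'$ only the top $N'$ balls matter, so we may start from a finite configuration. Theorem 2 then bounds $N'v_{\mu'}$. Since $N/N'=1+O(1/N)$, the upper bound follows.

Finally, the geometric law satisfies the hypothesis of (a), because $1-kp\le(1-p)^{k-1}\le1$. The formula for $C_{\rm BE}$ follows from
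$$L_N^{-2}=\frac1{\log^2N}-\frac{6\log\log N}{\log^3N}+o(\log^{-3}N). \tag{27}$$

### The noisy FKPP equation

Take continuous initial data with $\mathbf 1_{(-\infty,-a]}\le u_0\le\mathbf 1_{(-\infty,a]}$ for some $a>0$. For large $N$, Mueller and Sowers [MS] proved that $t^{-1}\sup\{x:u(t,x)>0\}$ converges almost surely to a constant $v$, the front speed. They also proved that the diameter of the interface $\{x:0<u(t,x)<1\}$ converges in law. Hence $\mathbf Eu(t,rt)$ tends to $1$ for $r<v$ and to $0$ for $r>v$.

Let $X_t$ be a system of Brownian particles with generator $\partial_x^2$ and binary branching at rate one, in which each pair coalesces at rate $N^{-1}d\ell^{ij}_t$. Here $\ell^{ij}_t=\int_0^t\delta_0(x_i-x_j)\,ds$ is the intersection local time. Shiga's duality ([S]; see [MMQ, (1.36)]) gives
$$1-\mathbf Eu(t,x)=\mathbf E_{\delta_x}\prod_{y\in X_t}(1-u_0(y)).$$
By reflection symmetry,
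$$\mathbf P_{\delta_0}(\max X_t\ge x+a)\le\mathbf Eu(t,x)\le\mathbf P_{\delta_0}(\max X_t\ge x-a).$$
Therefore $\max X_n/n\to v$ in probability.

At a coalescence we may choose which of the two particles to remove, without changing the law of $X$. If we never remove the initial particle, then $\max X_t$ lies between a Brownian motion and $\max Y_t$. This gives uniform integrability, so $m_n(\delta_0)/n\to v$. It also gives the moment bound in (A4). Preferentially removing any added particles and their descendants gives the monotonicity in (A4).

Here $\Lambda(\theta)=1+\theta^2$ and $\theta_*=1$. It remains to check (A3) and (A2).

*Condition (A3).* Let $p_t$ be the heat kernel. For two independent particles started at $x$ and $x'$,
$$\mathbf E\int_0^1e^{2\alpha x_i(t)}d\ell^{ij}_t=\int_0^1\!\!\int e^{2\alpha y}p_t(x,y)p_t(x',y)\,dy\,dt\le Ce^{\alpha(x+x')}\int_0^1\frac{dt}{\sqrt t}. \tag{28}$$
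The expected sum over removals in (25) is at most $N^{-1}$ times the expected sum of these weighted local times over all pairs in $Y$.

By (28), pairs descending from distinct initial particles $x,x'$ contribute at most $Ce^{\alpha(x+x')}$. Pairs that split at a given branching event, located at $z$, contribute at most $Ce^{2\alpha z}$. The expected sum of $e^{2\alpha z}$ over the branching events in $[0,1]$ is at most $C\langle\mathbf x,e_{2\alpha}\rangle$. The total is at most $C\langle\mathbf x,e_\alpha\rangle^2$, which proves (A3).

*Condition (A2).* We may assume $n:=\mathbf x([y,y+1])\ge N$. Label these particles $1,\dots,n$. Give all other particles, including newborns, larger labels. At each coalescence remove the larger label.

Let $m=\lfloor n/2\rfloor$, and let $D$ be the expected number of the particles $1,\dots,m$ removed by time one. For $m<i\le n$, continue the path of $i$ after any removal, and put
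$$U_i=\sum_{j\le m}\ell_1^{ij}\,\mathbf 1\{j\text{ is alive at time }1\}.$$
Given the paths and the coalescences among $1,\dots,m$, particle $i$ survives with probability at most $e^{-U_i/N}$.

The particles start within distance one of each other, so $\mathbf E\ell_1^{ij}\ge c$ and $\mathbf E(\ell_1^{ij})^2\le C$. The Cauchy–Schwarz inequality gives
$$\mathbf EU_i\ge cm-C\sqrt{mD},\qquad\mathbf EU_i^2\le Cm^2.$$
If $D/m$ is below a small constant, the Paley–Zygmund inequality gives $\mathbf P(U_i\ge cm)\ge c$. Since $m\ge N/3$, each $i>m$ is then removed with probability at least $c$. So, whatever the value of $D$, at least $c_3n$ of the $n$ particles are removed on average, for a constant $c_3>0$.

For large $B$, on average at most $c_3n/2$ of their $n$ Brownian paths end outside $[y-B,y+B]$. This proves (A2).

Theorem 2 gives $v=2-\pi^2/L_N^2+O(\log^{-3}N)$. With (27), this proves (d). $\square$
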